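\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,a4wide}

\let\le\leqslant
\let\ge\geqslant
\let\phi\varphi
\let\epsilon\varepsilon
\let\setminus\smallsetminus

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Cl}{Cl}
\newcommand{\an}{{\rm an}}
\newcommand{\Cinf}{{\mathbb C}_\infty}
\newcommand{\BA}{{\mathbb A}}
\newcommand{\BF}{{\mathbb F}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\Gm}{{\mathbb G}_{\rm m}}
\newcommand{\CH}{{\cal H}}
\newcommand{\CL}{{\cal L}}
\newcommand{\CM}{{\cal M}}
\newcommand{\CO}{{\cal O}}
\newcommand{\CP}{{\cal P}}
\newcommand{\tO}{\tilde\Omega}
\newcommand{\tX}{\tilde X}
\newcommand{\tx}{\tilde x}

\numberwithin{equation}{section}
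\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rem}[equation]{Remark}
\newenvironment{Proof}{\noindent{\bf Proof.}\ }{\hspace*{\fill}$\square$\par\medskip}

\begin{document}

\title{Finite volume and algebraicity\\ in quotients of the Drinfeld period domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Basson, Breuer and Pink identified analytic and algebraic modular forms on a Drinfeld modular variety. We extend their theorem to every closed analytic subvariety of finite volume, and we show that these are exactly the algebraic subvarieties. The second statement holds for the quotient of the period domain by an arbitrary lattice, which we prove to be quasi-projective. This includes the non-cocompact unitary lattices. For every lattice, the modular forms on a subvariety of finite volume are algebraic and the volume gives the leading term of their dimension.
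\end{abstract}

\tableofcontents

\section*{Introduction}

Let $K$ be a local field of characteristic $p$, let $\Cinf$ be the completion of an algebraic closure of $K$, and let $\Omega$ be the Drinfeld period domain of rank $r\ge2$ for $K$. Suppose that $K=F_\infty$ for a global function field $F$ and that $\Gamma<\GL_r(F)$ is a sufficiently small congruence subgroup. Then $X=\Gamma\backslash\Omega$ is a component $M$ of a moduli space of Drinfeld modules. Basson, Breuer and Pink \cite[Thm.\,10.9]{BBP} proved that the analytic modular forms of weight $k$ for $\Gamma$ are the sections of an invertible sheaf $\CL^k$ over the Satake compactification $\overline M$ of \cite{Pink}. Their proof starts from the variety supplied by the moduli problem and examines a form along each boundary divisor, using the charts of Kapranov \cite{Kapranov} and H\"aberli \cite{Haeberli}.

In this article we replace $X$ by an arbitrary closed analytic subvariety $Y$, and $\Gamma$ by an arbitrary lattice. Then neither an algebraic structure nor a boundary is given in advance. What remains is an invariant metric on $\CL$. It assigns a volume to $Y$, and it lets us define the space $\CM_k(Y)$ of \emph{modular forms on $Y$} as the holomorphic sections of $\CL^k$ of moderate growth over the normalisation of $Y$.

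Let $\Gamma<\SL_r(K)$ be any lattice acting freely on $\Omega$. We prove that $X$ is a quasi-projective variety in a canonical way (Theorem \ref{QP}). Our main result, Theorem \ref{Main}, says that an irreducible closed analytic subvariety $Y\subset X$ is algebraic if and only if its volume is finite. In that case all modular forms on $Y$ are algebraic and each $\CM_k(Y)$ has finite dimension. If $n=\dim Y\ge1$, then whether or not the volume is finite,
$$\lim_{k\to\infty}\ n!\,k^{-n}\dim\CM_k(Y)\ =\ \vol(Y).$$
For the congruence subgroups above and $\vol(Y)<\infty$, Theorem \ref{Satake} gives
$$\CM_k(Y)\ =\ H^0(\overline Y,\CL^k)\qquad\hbox{and}\qquad \vol(Y)\ =\ \deg_\CL\overline Y,$$
where $\overline Y$ is the normalisation of the closure of $Y$ in $\overline M$. The case $Y=X$ is the comparison of \cite{BBP}, with the condition at infinity expressed by growth. The finiteness of the covolume cannot be dropped (Corollary \ref{Covol}), whereas the freeness of the action is only a convenience (Remark \ref{NotFine}). For general lattices we do not construct a canonical compactification or a model over a global field.

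\medskip
For cocompact lattices the algebraicity of $X$ is due to Mumford \cite{Mumford}, Mustafin \cite{Mustafin} and Kurihara \cite{Ku80}. Congruence subgroups of inner forms of $\GL_r$ are related to the moduli of $\cal D$-elliptic sheaves \cite{LRS}. We know of no published algebraicity theorem for the non-cocompact unitary lattices. These exist for every $r\ge3$; an example is
$$\bigl\{g\in\SL_r(\BF_q[\pi,\pi^{-1}])\bigm| g\,w\,\bar g^{T}=w\bigr\}\ <\ \SL_r\bigl(\BF_q((\pi))\bigr),$$
where $\bar\pi=\pi^{-1}$ and $w$ is the antidiagonal permutation matrix. For Drinfeld modular varieties, several characterisations of the condition at infinity were given by Gekeler \cite{Gekeler}.

Our results are modelled on the complex theorems of Baily and Borel \cite{BB}, of Siu--Yau \cite{SY} and Mok--Zhong \cite{MZ} on manifolds of finite volume, and of Stoll and Bishop \cite{Bishop} on analytic sets of finite volume. The passage from dimension bounds to algebraic dependence is Siegel's. We count sections by means of Okounkov bodies, as in \cite{KK} and \cite{LM}. Our Poincar\'e series are relatives of those studied in rank two by Kurihara \cite{Ku94} and by Berger-Guesneau and Papikian \cite{BP}, who also announce a construction in higher rank.

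\subsubsection*{Outline of this paper}

In Section \ref{Sec:Forms} we define modular forms and construct enough of them as Poincar\'e series. Section \ref{Sec:Red} recalls reduction theory and shows that these series decrease rapidly. In Section \ref{Sec:Vol} we prove the limit formula above.

The next two sections make $X$ algebraic. In Section \ref{Sec:Charts} we cover it by affine varieties. The main point is that a birational model has only finitely many divisors which miss $X$; this is proved with logarithmic derivatives in characteristic $p$. In Section \ref{Sec:QP} we show that finitely many charts suffice, because the \'etale cohomology of $X$ is finite.

Section \ref{Sec:Main} contains the main theorem, and Section \ref{Sec:Satake} specialises it to Drinfeld modular varieties.

\section{Modular forms and Poincar\'e series}
\label{Sec:Forms}

Write $K=\BF_q((\pi))$ with $|\pi|=q^{-1}$. Analytic spaces are taken over $\Cinf$ in the sense of Berkovich \cite{Ber90}, and their $\Cinf$-valued points are called \emph{classical}. For irreducible components and normalisation, and their compatibility with analytification, see \cite{Conrad}. The letters $c,c'$ denote positive constants which may change from line to line.

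Let $\tO\subset\BA^{r,\an}$ be the space of column vectors $\omega$ with $l\omega\ne0$ for all non-zero row vectors $l\in K^r$, so that $\Omega=\tO/\Gm$. Each $\omega$ defines a norm $l\mapsto|l\omega|$ on $K^r$. Put
$$v(\omega):=\min\prod_{i=1}^r|l_i\omega|,\qquad |\omega|:=\max_i|\omega_i|,\qquad h(\omega):=\frac{|\omega|}{v(\omega)^{1/r}}\ \ge1.$$
The minimum runs over the bases $(l_i)$ of determinant $1$ and is attained at the orthogonal ones. The function $v$ is continuous, and $v(g\omega)=|\det g|\,v(\omega)$ for $g\in\GL_r(K)$. Completing a unimodular vector to an integral basis shows that
\begin{equation}\label{lower}
|l\omega|\ \ge\ |l|\cdot v(\omega)\cdot|\omega|^{1-r}.
\end{equation}
Hence $h$ is a function on $\Omega$ whose sublevel sets are compact. A function $f$ on $\tO$ has \emph{weight} $k$ if it is homogeneous of degree $-k$. Then $\|f\|:=|f|\,v^{k/r}$ is a function on $\Omega$, and its formation commutes with the action of $\SL_r(K)$.

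Let $\Omega_0\subset\Omega$ be the locus where the standard basis is orthogonal and $|\omega_1|\le\dots\le|\omega_r|\le q|\omega_1|$. Its translates under $\SL_r(K)$, which we call \emph{chambers}, form a locally finite affinoid covering of $\Omega$; see \cite[\S6]{Drinfeld}. The Shilov boundary of a chamber consists of \emph{vertices}, that is, of $\GL_r(K)$-translates of the Gauss point. On $\Omega_0$ we have $\|f\|^r=|f^r\cdot(\omega_1\cdots\omega_r)^k|$. So for holomorphic $f$ the maximum of $\|f\|$ over a chamber is attained at a vertex.

\medskip
We call a discrete subgroup $\Gamma<\SL_r(K)$ \emph{fine} if it acts freely on $\Omega(\Cinf)$, and a \emph{lattice} if it has finite covolume. Fix a fine group $\Gamma$. The spaces $X:=\Gamma\backslash\Omega$ and $\tX:=\Gamma\backslash\tO$ are smooth, separated, connected and without boundary, and $\tX\to X$ is a $\Gm$-torsor. The functions of weight $k$ on $\tX$ form the $k$-th power of an invertible sheaf $\CL$ on $X$, and $\|\cdot\|$ is a metric on it. Let $h_\Gamma(x)$ be the minimum of $h$ over the fibre above $x\in X$.

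A \emph{subvariety} of $X$ means a reduced closed analytic subspace $Y$. Its normalisation is denoted $Y^\nu$.

\begin{Def}\label{DefMF}
A \emph{modular form of weight $k$} on an irreducible subvariety $Y\subset X$ is a section $f\in H^0(Y^\nu,\CL^k)$ such that $\|f\|\,h_\Gamma^{-N}$ is bounded for some $N$. It is a \emph{cusp form} if $\|f\|\,h_\Gamma^{N}$ is bounded for all $N$. The space of modular forms is denoted $\CM_k(Y)$.
\end{Def}

The ring $\CM_*(Y):=\bigoplus_{k\ge0}\CM_k(Y)$ is an integral domain. We abbreviate $R:=\CM_*(X)$ and view its elements as functions on $\tX$. To construct some, set $\omega_0:=\pi\omega_r$ and
$$\theta_0:=\frac1{\omega_1\cdots\omega_r},\qquad \theta_i:=\theta_0\cdot\frac{\omega_i}{\omega_i+\omega_{i-1}}\quad(1\le i\le r),\qquad\theta:=\theta_0\theta_1\cdots\theta_r.$$

\begin{Lem}\label{theta}
We have $\|\theta\|\le1$, with equality on $\Omega_0$, and $\|\theta\|^r\le q/h$.
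\end{Lem}

\begin{Proof}
Each $\theta_i^{-1}$ is the product of a basis of determinant $1$ which is orthogonal over $\Omega_0$. Thus $\|\theta_i\|\le1$, with equality on $\Omega_0$. At a given point put $t:=\|\theta\|^{-1}$. Then $\|\theta_i\|\ge t^{-1}$ for all $i$, which gives $v\ge t^{-1}\prod|\omega_i|$ and $|\omega_{i-1}|\le t|\omega_i|$ for $1\le i\le r$. Hence $|\omega|\le qt^{r-1}|\omega_i|$ for $1\le i\le r$, and so $h\le qt^r$.
\end{Proof}

Let $\phi$ be a finite sum of holomorphic functions on $\tO$ of positive weights whose norms tend to $0$ at infinity on $\Omega$. Since $\Gamma$ acts properly, the product
\begin{equation}\label{Poincare}
\prod_{\gamma\in\Gamma}\bigl(1+T\cdot\phi\circ\gamma\bigr)\ =\ 1+\sum_{j\ge1}e_j(\phi)\,T^j
\end{equation}
converges locally uniformly on $\tO\times\BA^{1,\an}$. Each $e_j(\phi)$ has finitely many homogeneous components. These are $\Gamma$-invariant, and their norms tend to $0$ at infinity on $X$. Let $\CP\subset R$ be the graded algebra without unit generated by all these components, for all $\phi$.

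\begin{Prop}\label{Enough}
\begin{itemize}
\item[(a)] The elements of $\CP$ have no common zero and separate the classical points and tangent vectors of $\tX$.
\item[(b)] For any classical $x\in X$ and all $k\gg0$, some element of $\CP_k$ does not vanish at $x$.
\item[(c)] For any compact $Q\subset X$ there are $f_0,\dots,f_N\in\CP$ of equal weight with $\max_i\|f_i\|\le1$ on $X$, such that on some open neighbourhood of $Q$ equality holds and $(f_0:\ldots:f_N)$ is a locally closed embedding.
\end{itemize}
\end{Prop}

\begin{Proof}
(a) Consider classical points $\omega,\omega'\in\tO$ with $\omega'\notin\Gamma\omega$ and a tangent vector $\partial\ne0$ at $\omega$. By Lemma \ref{theta} we may take $\phi=\theta^{r+1}\cdot(a_0+\sum_{i=1}^r a_i\omega_i)$ with $a_i\in\Cinf$. The map $\omega\mapsto\theta^{r+1}\cdot(1,\omega)$ is an injective immersion, $\Gamma$ is countable, and $\Cinf$ is uncountable. So we can arrange that $\phi(\omega)\ne0$, that $\partial\phi\ne0$, and that $\phi$ takes the value $\phi(\omega)$ at no other point of $\Gamma\omega\cup\Gamma\omega'$. For $T=-\phi(\omega)^{-1}$ the product (\ref{Poincare}) then vanishes at $\omega$, does not vanish at $\omega'$, and has non-zero derivative along $\partial$. This proves (a).

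(b) Let $d$ be the greatest common divisor of the weights of the forms in $\CP$ which do not vanish at $x$, and let $\tx\in\tX$ be a classical point above $x$. Then $\CP$ does not separate $\tx$ from $\zeta\tx$ when $\zeta^d=1$, and if $p\mid d$ it is killed by the Euler vector field at $\tx$. Thus $d=1$ by (a), and (b) follows.

(c) Let $Q'$ be a compact neighbourhood of $Q$, and cover it by the images of finitely many chambers $g^{-1}\Omega_0$. We have $\|e_j(\theta\circ g)\|\le1$ everywhere. At a point $\omega\in g^{-1}\Omega_0$ equality holds when $j$ is the number of $\gamma$ with $\|\theta\|(g\gamma\omega)=1$, and this number is positive and bounded on the chamber. Suitable powers of finitely many $e_j(\theta\circ g)$ therefore satisfy the conditions on norms.

For any two classical points of $X$, (b) yields a quotient $u$ of forms in $\CP$ which has weight $1$ and is invertible at both. On the section $u=1$ of $\tX$, a form $f$ of weight $k$ agrees with $f/u^k$. So by (a), quotients of forms of equal weight separate points and tangent vectors of $X$. The loci where a given finite set of forms fails to do so are Zariski closed, so finitely many forms suffice over $Q'$. We adjoin these, pass to monomials of a common weight, and scale the new forms by a small constant.
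\end{Proof}

\section{Reduction theory}
\label{Sec:Red}

In this section $\Gamma$ is a lattice. We collect the known results on its structure in the following form.

\begin{Prop}\label{Red}
After conjugating $\Gamma$ in $\GL_r(K)$, there exist finitely many elements $g_i\in\SL_r(K)$, a compact set $E\subset\SL_r(K)$, and non-scalar diagonal matrices $z_1,\dots,z_s\in\SL_r(K)$, whose entries are powers of $\pi$ of non-decreasing absolute value, with the following properties. Put $\Gamma_i:=g_i^{-1}\Gamma g_i$, and let $S^+$ be the monoid generated by the $z_j$.
\begin{itemize}
\item[(a)] $\SL_r(K)=\bigcup_i\Gamma g_iS^+E$.
\item[(b)] Let $N_j$ be the unipotent radical of the block lower triangular parabolic subgroup whose Levi factor is the centraliser of $z_j$. Then $\Gamma_i\cap N_j$ is cocompact in $N_j$.
\item[(c)] If $s>0$, there is a matrix $\xi\ne0$ with $\xi^2=0$ and $z^{-1}\xi z=(z_{11}/z_{rr})\,\xi$ for all $z\in S^+$, such that each group $\{\tau\in K\mid 1+\tau\xi\in\Gamma_i\}$ is cocompact in $K$.
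\end{itemize}
\end{Prop}

\begin{Proof}
If $\Gamma$ is cocompact, take $s=0$. Assume that it is not.

Let $r=2$. By Raghunathan \cite{Raghunathan} and Lubotzky \cite[\S6]{Lubotzky}, the quotient of the tree is the union of a finite graph and finitely many rays, and each ray lifts to a ray towards an end whose unipotent stabiliser meets $\Gamma$ cocompactly. This is the assertion, with $z_1={\rm diag}(\pi,\pi^{-1})$ and $\xi=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$.

Let $r\ge3$. By the arithmeticity theorem of Margulis and Venkataramana \cite[Ch.\,IX]{Margulis}, \cite{Venky}, there are a global field $F$ with completion $F_\infty=K$ and an $F$-form $\bf G$ of $\SL_r$, split over $K$, such that $\Gamma$ is commensurable with the group of points of $\bf G$ integral outside $\infty$. Here $\bf G$ is either $\SL_m(D)$ for a central division algebra $D$ over $F$, or ${\rm SU}_m(D)$ for a hermitian form over a central division algebra $D$ over a separable quadratic extension $F'/F$ in which $\infty$ splits. The degree of $D$ is $d=r/m$, and $\bf G$ is isotropic.

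Choose a basis of $D^m$, namely a Witt basis in the unitary case. After conjugation a maximal $F$-split torus becomes diagonal, with its first $d$ entries equal and its last $d$ entries equal, and a minimal $F$-parabolic subgroup becomes block lower triangular. Let the $z_j$ be the values at $\pi^{-1}$ of positive multiples of the fundamental coweights. Then (a), with $g_i\in{\bf G}(F)$, is the reduction theory of Behr and Harder; see \cite{Harder}, \cite{Springer}. The $N_j$ are the unipotent radicals of the standard maximal $F$-parabolic subgroups, which gives (b). For (c) let $\xi$ be the matrix over $D$ whose only non-zero entry is in position $(m,1)$ and is equal to $1$, respectively to a non-zero element of $F'$ of trace zero. Then $1+F\xi\subset{\bf G}(F)$, and (c) follows.
\end{Proof}

\begin{Prop}\label{Decay}
If $\Gamma$ is a fine lattice, all homogeneous elements of $\CP$ are cusp forms.
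\end{Prop}

\begin{Proof}
We may assume that $s>0$ and consider a homogeneous component $f$ of $e_j(\phi)$. It is a sum $\sum_I\phi_I$ over the subsets $I\subset\Gamma$ with $j$ elements, where $\phi_{I\gamma}=\phi_I\circ\gamma$ and the $\|\phi_I\|$ are uniformly bounded. By Proposition \ref{Red} (a) it suffices to estimate $\|f\|$ at classical points $\omega=g_iz\omega'$, with $z\in S^+$ and $\omega'$ in a fixed compact subset of $\tO$. Put $\delta:=|z_{rr}/z_{11}|$, so that $h(\omega)\le c\delta$.

There is an $\epsilon\in|K^\times|$, independent of $\omega$, such that for $|\tau|\le\epsilon\delta$ the point
$$\omega(\tau)\ :=\ g_i(1+\tau\xi)z\omega'\ =\ g_iz\bigl(1+\tau z_{11}z_{rr}^{-1}\xi\bigr)\omega'$$
defines the same norm on $K^r$ as $\omega$. Thus $\phi_I(\omega(\tau))$ is a power series in $\tau$ converging on this disc, and $v(\omega(\tau))$ is constant. The finite group
$$W\ :=\ \{\tau\in K\mid 1+\tau\xi\in\Gamma_i,\ |\tau|\le\epsilon\delta/q\}$$
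has at least $c'\delta$ elements. It acts on the sets $I$ by right translation through $g_i(1+\tau\xi)g_i^{-1}$, with stabilisers of order at most $j$. The contribution of one orbit to $f(\omega)$ is therefore $\sum_{\tau\in W'}\phi_I(\omega(\tau))$, where $W'\subset W$ is an $\BF_p$-complement to the stabiliser and $\#W'\ge\#W/j$.

The polynomial $\prod_{\tau\in W'}(T-\tau)$ is additive, so its derivative is constant. Expanding its logarithmic derivative at infinity gives $\sum_{\tau\in W'}\tau^m=0$ for $0\le m<\#W'-1$. The Cauchy estimates now yield $\|f\|(\omega)\le c\,q^{-\#W/j}\le c\,q^{-c'h(\omega)}$.
\end{Proof}

\section{Volumes and dimensions}
\label{Sec:Vol}

Let $Y$ be a reduced separated analytic space of pure dimension $n\ge1$ without boundary. Call a metric on an invertible sheaf $\cal N$ on $Y$ \emph{admissible} if locally there are finitely many sections $f_i$ of some positive power of $\cal N$ with $\max_i\|f_i\|=1$. To such a metric Chambert-Loir and Ducros \cite[\S\S5--6]{CLD} attach a positive Radon measure $c_1({\cal N},\|\cdot\|)^n$. We use these properties of it.
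\begin{itemize}
\item[(M1)] It is local on $Y$ and additive over irreducible components. It is unchanged by scaling the metric and is multiplied by $m^n$ on passing to ${\cal N}^m$. It satisfies the projection formula for finite morphisms.
\item[(M2)] Two admissible metrics which agree outside a compact set give the same total mass. (The difference of the measures is $d'd''$ of a current with compact support.)
\item[(M3)] For a projective variety $Z\subset\BP^N$ and the standard metric on $\CO(1)$, the total mass is $\deg Z$.
\item[(M4)] Suppose that on an open polyannulus with coordinates $t_1,\dots,t_n$ a generating section has norm $1/\max_i|a_it^{\alpha_i}|$, and that all $|a_it^{\alpha_i}|$ agree at some point of the skeleton. Then that point has mass $n!\,\Leb(\conv\{\alpha_i\})$, where $\Leb$ is Lebesgue measure.
\end{itemize}
By Proposition \ref{Enough} (c) the metric on $\CL$ is admissible, for any fine group $\Gamma$.

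\begin{Def}
For a subvariety $Y\subset X$ of pure dimension $n\ge1$ put $\mu_Y:=c_1(\CL|_Y,\|\cdot\|)^n$. The \emph{volume} $\vol(Y)\in[0,\infty]$ is the total mass of $\mu_Y$.
\end{Def}

For the rest of this section let $Y\subset X$ be irreducible of dimension $n\ge1$. Let $d_k(Y)$ be the dimension of the image of $R_k\to\CM_k(Y)$.

\begin{Prop}\label{LowerBound}
For any fine group $\Gamma$ we have $\ \vol(Y)\le\liminf_k n!\,k^{-n}d_k(Y)$.
\end{Prop}

\begin{Proof}
By Proposition \ref{Enough} (b) there is a $j_0$ with $d_{k+j}(Y)\ge d_k(Y)$ for all $k$ and all $j\ge j_0$. So the limit inferior may be computed along the multiples of any $m\ge1$.

Given a compact set $Q\subset Y$, choose forms $f_i$ of weight $m$ as in Proposition \ref{Enough} (c), and let $Z\subset\BP^N$ be the Zariski closure of the image of $Y$. The Hilbert function of $Z$ at $j$ is at most $d_{mj}(Y)$. If $\dim Z>n$, the limit inferior is infinite. Otherwise a neighbourhood of $Q$ in $Y$ is identified with a union of irreducible components of an open subset of $Z^\an$, and $\CL^m$ is identified isometrically with $\CO(1)$. By (M1) and (M3),
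$$\mu_Y(Q)\ \le\ m^{-n}\deg Z\ \le\ \liminf_j\ n!\,(mj)^{-n}d_{mj}(Y).$$
Now let $Q$ exhaust $Y$.
\end{Proof}

\begin{Prop}\label{UpperBound}
Suppose that $\Gamma$ is a fine lattice and that $\vol(Y)<\infty$. Then every $\CM_k(Y)$ has finite dimension, $\vol(Y)>0$, and $\ \limsup_k n!\,k^{-n}\dim\CM_k(Y)\le\vol(Y)$.
\end{Prop}

\begin{Proof}
Choose a smooth classical point $y\in Y$, a generator of $\CL$ near $y$, and local coordinates $t_1,\dots,t_n$ at $y$ which are quotients of forms of equal weight whose denominators do not vanish at $y$. For a modular form $f\ne0$ on $Y$ let $\alpha(f)\in\BZ_{\ge0}^n$ be the lexicographically smallest exponent in its Taylor series. Put
$$A_k:=\{\alpha(f)\mid 0\ne f\in\CM_k(Y)\},\qquad \Delta:=\bigcup_{k\ge1}\tfrac1k\conv(A_k).$$
Then $\dim\CM_k(Y)=\#A_k$ whenever $A_k$ is finite. Since $A_k+A_{k'}\subset A_{k+k'}$, the union is directed under divisibility and $\Delta$ is convex. It has interior points by the choice of coordinates.

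By Propositions \ref{Enough} and \ref{Decay} there is a cusp form $s$ on $X$, of weight $w$ say, with $s(y)\ne0$. We claim that any non-zero $f_0,\dots,f_N\in\CM_k(Y)$ satisfy
\begin{equation}\label{Claim}
n!\,\Leb\bigl(\conv\{\alpha(f_i)\}\bigr)\ \le\ (k+w)^n\vol(Y).
\end{equation}
Choose integers $b_1\gg b_2\gg\dots\gg b_n\gg0$. On a thin open polyannulus around the radii $|t_j|=q^{-b_j}$ the term with exponent $\alpha(f_i)$ dominates the series of $sf_i$, so that $|sf_i|=|a_it^{\alpha(f_i)}|$ there. After scaling the $f_i$ we may assume that these values agree at the point $\eta$ of the skeleton with the given radii. For $\epsilon\in|\Cinf^\times|$ consider the metric
$$\|\cdot\|'\ :=\ \frac{\|\cdot\|}{\max\{\epsilon,\|sf_0\|,\dots,\|sf_N\|\}}$$
on $\CL^{k+w}$ over $Y^\nu$. It is admissible. As the $\|sf_i\|$ tend to $0$ at infinity, it equals $\epsilon^{-1}\|\cdot\|$ outside a compact set. By (M1) and (M2) its total mass is the right hand side of (\ref{Claim}). For small $\epsilon$, its mass at $\eta$ is the left hand side by (M4). This proves the claim.

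Letting $k$ become large and divisible in (\ref{Claim}) gives $0<n!\,\Leb(\Delta)\le\vol(Y)$. A convex set of finite positive measure is bounded. Therefore, for $k\ge1$,
$$\dim\CM_k(Y)\ \le\ \#(k\Delta\cap\BZ^n)\ =\ \bigl(\Leb(\Delta)+o(1)\bigr)k^n.$$
For $k\le0$ the finiteness follows on multiplying by a power of $s$.
\end{Proof}

\begin{Thm}\label{HS}
For any fine lattice $\Gamma$ and any irreducible subvariety $Y\subset X$ of dimension $n\ge1$ we have
$$\lim_{k\to\infty}n!\,k^{-n}d_k(Y)\ =\ \lim_{k\to\infty}n!\,k^{-n}\dim\CM_k(Y)\ =\ \vol(Y)\ \in\ (0,\infty].$$
\end{Thm}

\begin{Proof}
Combine Propositions \ref{LowerBound} and \ref{UpperBound}.
\end{Proof}

\begin{Cor}\label{Covol}
A fine group $\Gamma$ is a lattice if and only if $\dim\CM_k(X)=O(k^{r-1})$.
\end{Cor}

\begin{Proof}
The group $\SL_r(K)$ acts properly and cocompactly on $\Omega$ and preserves $\mu_\Omega$, and by (M1) the measure $\mu_X$ is the quotient of $\mu_\Omega$ by $\Gamma$. By unfolding, $\vol(X)$ is the covolume of $\Gamma$ times a finite constant independent of $\Gamma$. This constant is positive, by Proposition \ref{UpperBound} for any one fine lattice. Now apply Propositions \ref{LowerBound} and \ref{UpperBound} with $Y=X$.
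\end{Proof}

\section{Affine charts}
\label{Sec:Charts}

From now on $\Gamma$ is a fine lattice. By the preceding section $R_0=\Cinf$ and
\begin{equation}\label{Growth}
\dim R_{\le k}\ =\ O(k^r).
\end{equation}
For a form $f$ we write $X_f$ and $\tX_f$ for the loci where $f\ne0$. Our aim is to identify $\tX_f$ with $(\Spec R[1/f])^\an$ for sufficiently many $f$.

\begin{Lem}\label{Jac}
For non-zero homogeneous meromorphic functions $u_1,\dots,u_r$ on $\tO$, the function $\det\bigl(u_i^{-1}\,\partial u_i/\partial\omega_j\bigr)$ has weight $r$ and has norm $\le1$ at every vertex.
\end{Lem}

\begin{Proof}
The assertion is invariant under $\GL_r(K)$, because $v$ transforms by $|\det|$. At the Gauss point of the unit polydisc we have $v=1$ and $|\partial u/\partial\omega_j|\le|u|$ for all $u$.
\end{Proof}

Fix a classical point $\tx\in\tX$. By Proposition \ref{Enough} (a) there are homogeneous $s,t_1,\dots,t_r\in\CP$ such that $s$ and $J:=\det(\partial t_i/\partial\omega_j)$ do not vanish at $\tx$. Growth can be tested at vertices, so $J\in R$ by Lemma \ref{Jac}.

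The $t_i$ are algebraically independent, and by (\ref{Growth}) the domain $R$ has finite rank over $\Cinf[t_1,\dots,t_r]$. So its field of fractions is finitely generated. A homogeneous element of this field which is integral over $R$ is holomorphic and of moderate growth, hence lies in $R$. We can therefore choose a normal finitely generated graded subalgebra $B\subset R$ which has the same field of fractions and contains $s$, $J$ and the $t_i$. Put $Z:=\Spec B$, a variety of dimension $r$, and let $\iota:\tX\to Z^\an$ be the natural morphism.

\begin{Lem}\label{Etale}
The morphism $\iota$ is \'etale on $\tX_J$. Every element of $R$, viewed as a rational function on $Z$, is regular at the images of the classical points of $\tX_J$.
\end{Lem}

\begin{Proof}
Let $y\in\tX_J$ be classical with image $z$. The composite $\hat\CO_{\BA^r,t(y)}\to\hat\CO_{Z,z}\to\hat\CO_{\tX,y}$ is an isomorphism, so the second map is surjective. Since $Z$ is normal, $\hat\CO_{Z,z}$ is a domain of dimension $r$. Thus the second map is an isomorphism. A rational function which lies in $\hat\CO_{Z,z}$ lies in $\CO_{Z,z}$ by faithful flatness.
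\end{Proof}

Call a $\Gm$-stable prime divisor of $Z$ \emph{missing} if it does not meet $\iota(\tX_J)$. By Lemma \ref{Etale} a modular form can have poles only along missing divisors.

\begin{Lem}\label{Missing}
There are only finitely many missing divisors.
\end{Lem}

\begin{Proof}
By the theorem of the base \cite[Ch.\,6]{Lang}, the divisor class group of a normal projective variety over $\Cinf$ is an extension of a finitely generated group by a divisible one. Hence $\Cl(Z)/p\Cl(Z)$ is finite. Suppose that there are infinitely many missing divisors $D_i$. Then the kernel of $\bigoplus_i\BF_pD_i\to\Cl(Z)/p\Cl(Z)$ has infinite dimension.

For each element of the kernel there is a rational function $u$ with divisor $\sum a_iD_i+pD'$. Every divisor class contains a $\Gm$-stable divisor, so we may take $D'$ stable; then $u$ is homogeneous, because $B^\times=\Cinf^\times$. The form $du/u$ has residue $a_i$ along $D_i$. These forms thus span a $\Cinf$-vector space of infinite dimension.

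On the other hand, locally on $\tX_J$ the function $u$ is a unit times a $p$-th power, so $du/u$ is holomorphic there. On $\tX$ it has at most simple poles. Hence $J\,du/u$ is holomorphic on $\tX$, and so are the functions $F_1,\dots,F_r$ defined by
$$J\cdot\frac{du}{u}\wedge\bigwedge_{j\ne i}dt_j\ =\ F_i\cdot d\omega_1\wedge\dots\wedge d\omega_r.$$
By Lemma \ref{Jac} we have $\|F_i\|\le\|J\|\prod_{j\ne i}\|t_j\|$ at all vertices. So the $F_i$ are modular forms, and their weights do not depend on $u$. The linear map $du/u\mapsto(F_i)$ is injective, which contradicts (\ref{Growth}).
\end{Proof}

\begin{Lem}\label{Poles}
For each missing divisor $D$ there is a constant $c$ such that every $g\in R_k$ has a pole of order at most $ck$ along $D$.
\end{Lem}

\begin{Proof}
Suppose that $g$ has a pole of order $m\ge1$; then $k\ge1$. Let $\mathfrak a\subset B$ be the ideal of functions vanishing to order $\ge m$ along $D$. By the additivity of multiplicities, $\dim(B/\mathfrak a)_{\le t}\sim me\,t^{r-1}$ for $t\to\infty$, where $e>0$ depends only on $D$. Let $V_j$ be a complement of $\mathfrak a_{\le jk}$ in $B_{\le jk}$. The non-zero elements of $g^iV_j$ have their order along $D$ in the interval $[-im,-im+m)$. So the sum $\sum_{i=1}^jg^iV_j\subset R_{\le2jk}$ is direct, and (\ref{Growth}) gives
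$$j\cdot(me+o(1))\,(jk)^{r-1}\ \le\ c'(2jk)^r.$$
Letting $j\to\infty$ we obtain $m\le2^rc'k/e$.
\end{Proof}

We also need a version of the Bernstein--Walsh inequality.

\begin{Lem}\label{BW}
Let $V\subset\BA^N$ be a closed integral subvariety, and let $\Sigma,Q\subset V^\an$ be affinoid domains, with $\Sigma$ a polydisc. There is a constant $c$ such that $\sup_Q|g|\le c^k\sup_\Sigma|g|$ for all polynomials $g$ of degree $\le k$.
\end{Lem}

\begin{Proof}
It suffices to bound $|g(\eta)|$ for each of the finitely many Shilov points $\eta$ of $Q$. Extending the algebraically closed base field does not change $\sup_\Sigma|g|$, so we may assume that $\eta$ is classical. Choose an irreducible curve in $V$ through $\eta$ and the centre of $\Sigma$. On its normalisation choose closed discs around preimages of these two points, the second one mapping into $\Sigma$.

If $g$ vanishes on the curve, there is nothing to prove. Otherwise it induces a rational function of degree $\le c'k$ on the smooth completion. All slopes of $\log|g|$ on the Berkovich curve are then at most $c'k$ in absolute value. The suprema of $|g|$ on the two discs are its values at two fixed points of type~2, which are joined by a path of finite length. The lemma follows.
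\end{Proof}

\begin{Prop}\label{Chart}
For every classical point $x\in X$ there is a form $f\in R$ of positive weight with $f(x)\ne0$ such that:
\begin{itemize}
\item[(a)] $R\subset B'\subset R[1/f]$ for a finitely generated graded algebra $B'=\bigoplus_{k\ge0}B'_k$ with $B'_0=\Cinf$.
\item[(b)] The natural morphisms $\tX_f\to(\Spec R[1/f])^\an$ and $X_f\to(\Spec R[1/f]_0)^\an$ are isomorphisms.
\end{itemize}
\end{Prop}

\begin{Proof}
Apply the above to a point $\tx$ over $x$. By Lemma \ref{Missing} there is a homogeneous multiple $f\in B$ of $sJ$ which vanishes on all missing divisors but not at $\iota(\tx)$. Let $w$ be its weight. As $B$ is normal, Lemma \ref{Poles} gives an integer $a\ge1$ with $f^{ak}R_k\subset B$ for all $k$. Thus $R[1/f]=B[1/f]$, and (a) holds with
$$B'\ :=\ \bigoplus_{k\ge0}f^{-ak}B_{k(1+aw)},$$
which is isomorphic to a Veronese subring of $B$.

By Lemma \ref{Etale} and Proposition \ref{Enough} (a), the morphism $\iota:\tX_f\to Z_f^\an$ is \'etale and injective on classical points. We show that it is topologically proper. Choose homogeneous generators $b_j$ of $B'$ of weights $k_j>0$, and put $\rho:=\max_j|b_j|^{1/k_j}$. Choose a closed polydisc $\Sigma\subset\tX_f$ which $\iota$ maps isomorphically onto an affinoid domain. Lemma \ref{BW} for $V=\Spec B'$ and $Q=\{\rho\le1\}$ gives, by homogeneity,
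$$|g|\ \le\ c^k\rho^k\,\sup\nolimits_\Sigma|g|\quad\hbox{on $\tX_f$, for all $g\in R_k$.}$$
For any $y\in\tX_f$, Proposition \ref{Enough} (c) provides a form $g$ of some weight $k>0$ with $\|g\|\le1$ everywhere and $\|g\|(y)=1$. Then $|g(y)|=v(y)^{-k/r}$ and $\sup_\Sigma|g|\le(\min_\Sigma v)^{-k/r}$. Taking $k$-th roots shows that $v^{1/r}\rho\ge c'$ on $\tX_f$.

On the preimage of a compact subset of $Z_f^\an$, the function $\rho$ is bounded above and $|s|$ is bounded away from $0$. So $v$, and with it $\|s\|$, is bounded away from $0$ there. Since $\|s\|$ tends to $0$ at infinity, the preimage lies over a compact subset of $X$. Since $\|s\|$ is bounded, $v$ is also bounded above on it. Hence the preimage is compact.

As $\tX_f$ has no boundary, $\iota$ is proper and \'etale, thus a finite \'etale covering of the connected space $Z_f^\an$. By injectivity its degree is one. Finally, by Proposition \ref{Enough} (b) the map $Z_f\to\Spec R[1/f]_0$ is a $\Gm$-torsor, so the second isomorphism follows from the first.
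\end{Proof}

\section{Quasi-projectivity}
\label{Sec:QP}

It remains to see that finitely many of the charts $X_f$ cover $X$. Fix a prime $\ell$ which does not divide $\#\GL_r(\BF_q)$. Let $G:=\GL_r(K)$, let $I<G$ be the standard Iwahori subgroup, and let $\CH:=\BF_\ell[I\backslash G/I]$ be the Iwahori--Hecke algebra. We use the following known facts.
\begin{itemize}
\item[(H1)] Every double coset is invertible in $\CH$, and $\CH$ is a finite module over its centre, which is a finitely generated algebra. In particular $\CH$ is noetherian. See \cite{Vig02}.
\item[(H2)] The smooth $\BF_\ell$-representations of $G$ generated by their $I$-invariants are stable under subquotients, and $V\mapsto V^I$ is an equivalence from them to $\CH$-modules. They include the admissible representations $C^\infty(G/P,\BF_\ell)$ for all parabolic subgroups $P$. This is the theorem of Borel and Casselman in banal characteristic; see \cite{Vig98}, \cite{Vig02}.
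\item[(H3)] Each $H^b_c(\Omega,\BF_\ell)$ is a quotient of some $C^\infty(G/P,\BF_\ell)$. See \cite{SS} and \cite[\S3]{Dat}.
\end{itemize}
Here $H^*_c$ is \'etale cohomology with compact support. Its long exact sequences, its vanishing above twice the dimension, its comparison with the algebraic theory, and the trace map are found in \cite[\S\S5.2, 5.3, 7.1, 7.2]{Ber93}.

The next lemma uses the familiar principle that an automorphic function over a function field equals its constant term far out in a cusp.

\begin{Lem}\label{Hecke}
The right $\CH$-module $\BF_\ell[\Gamma\backslash G/I]$ is finitely generated.
\end{Lem}

\begin{Proof}
By Proposition \ref{Red} (a) and the Iwasawa decomposition, every double coset is represented, up to a scalar power of $\pi$, by an element $g=g_izbw$. Here $z\in S^+$, the element $b$ lies in a fixed finite set of lower triangular matrices, and $w$ is a permutation matrix. Scalars act through $\CH$. So it suffices to show that if $z=z'z_j$, where $z'\in S^+$ contains $z_j$ to a sufficiently high power, then $[\Gamma gI]\in[\Gamma g'I]\cdot\CH$ for $g':=g_iz'bw$.

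Put $I_w:=wIw^{-1}$ and $U:=I_w\cap N_j$. Conjugation by $z_j$ expands all matrix entries of $N_j$, and no element of $S^+$ contracts any of them. By Proposition \ref{Red} (b) we may therefore assume that
$$N_j\ =\ (\Gamma_i\cap N_j)\cdot z'b\,U\,(z'b)^{-1},$$
which implies that $g_iN_jz'bw\subset\Gamma g'I$. The Iwahori factorisation shows that $I_wz_j^{-1}I_w$ is a disjoint union of cosets $uz_j^{-1}I_w$ with $u\in U$, whose number is a power $p^e$. As $z_j$ is central in its parabolic subgroup modulo $N_j$, we have $zbuz_j^{-1}\in N_jz'b$. Consequently
$$[\Gamma gI]\cdot[Iw^{-1}z_j^{-1}wI]\ =\ \sum_u\,[\Gamma g_izbuz_j^{-1}wI]\ =\ p^e\cdot[\Gamma g'I].$$
The double coset on the left is invertible by (H1), so we are done.
\end{Proof}

\begin{Lem}\label{Coh}
The groups $H^i_c(X,\BF_\ell)$ are finite.
\end{Lem}

\begin{Proof}
Let $\varpi:\Omega\to X$ be the \'etale projection. The stalks of $\varpi_!\BF_\ell$ are free $\BF_\ell[\Gamma]$-modules of rank one, and its sheaf of coinvariants is $\BF_\ell$. This gives a spectral sequence
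$$H_a\bigl(\Gamma,H^b_c(\Omega,\BF_\ell)\bigr)\ \Longrightarrow\ H^{b-a}_c(X,\BF_\ell),\qquad 0\le b\le2r-2.$$
By (H2) and (H3), the representation $V:=H^b_c(\Omega,\BF_\ell)$ has a resolution by direct sums of copies of $\BF_\ell[G/I]$, which corresponds to a free resolution of $V^I$. The stabilisers in $\Gamma$ of the points of $G/I$ are finite of order prime to $\ell$, so this is a projective resolution over $\BF_\ell[\Gamma]$. Hence
$$H_a(\Gamma,V)\ \cong\ {\rm Tor}_a^\CH\bigl(\BF_\ell[\Gamma\backslash G/I],V^I\bigr).$$
By Lemma \ref{Hecke} and (H1) the first argument has a resolution by free modules of finite rank, and $V^I$ is finite. So these groups are finite.
\end{Proof}

\begin{Thm}\label{QP}
For any fine lattice $\Gamma<\SL_r(K)$, the pair $(X,\CL)$ has a unique algebraic structure for which all modular forms on $X$ are algebraic. With this structure $X$ is a smooth quasi-projective variety, and the modular forms of some weight embed it into a projective space.
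\end{Thm}

\begin{Proof}
Take finitely many forms $f_i$ as in Proposition \ref{Chart}. There is a finitely generated graded subalgebra $B\subset R$ which contains them and satisfies $B[1/f_i]=R[1/f_i]$ for all $i$. Thus $U:=\bigcup_iX_{f_i}$ is the analytification of an open subvariety of $\Proj B$. In particular $H^*_c(U,\BF_\ell)$ is finite. By Lemma \ref{Coh} and the long exact sequence, so is $H^*_c(T,\BF_\ell)$ for the reduced complement $T:=X\setminus U$.

Suppose that $T$ is non-empty of dimension $e$, and let $T^\circ\subset T$ be the locus where it is smooth of dimension $e$. The complement of $T^\circ$ has dimension $<e$, so $H^{2e}_c(T^\circ,\BF_\ell)\cong H^{2e}_c(T,\BF_\ell)$. The left hand side is a direct sum over the connected components of $T^\circ$, and each summand maps onto $\BF_\ell(-e)$ by the trace. Hence $T$ has only finitely many irreducible components of dimension $e$. Applying Proposition \ref{Chart} to a classical point of each, and adjoining the resulting forms, lowers the dimension of $T$.

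After finitely many steps we have $U=X$. Then $X$ is open in $\Proj B$ and the torsor $\tX$ is open in $\Spec B$. This gives an algebraic structure with the stated properties. For any other structure in which the modular forms are algebraic, they define an algebraic morphism to this one. Its analytification is an isomorphism, so it is an isomorphism. It respects the algebraic structures on $\CL$, because $\CL$ is locally generated by quotients of modular forms.
\end{Proof}

\section{Analytic versus algebraic subvarieties}
\label{Sec:Main}

We endow $X$ with the algebraic structure of Theorem \ref{QP}.

\begin{Thm}\label{Main}
Let $\Gamma<\SL_r(K)$ be a fine lattice and $Y\subset X$ an irreducible closed analytic subvariety of dimension $n\ge1$. The following are equivalent:
\begin{itemize}
\item[(a)] $Y$ is algebraic.
\item[(b)] $\vol(Y)<\infty$.
\item[(c)] $\dim\CM_k(Y)=O(k^n)$.
\end{itemize}
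If they hold, then for every integer $k$ the space $\CM_k(Y)$ has finite dimension and consists of algebraic sections of $\CL^k$ over $Y^\nu$.
\end{Thm}

\begin{Proof}
Conditions (b) and (c) are equivalent by Theorem \ref{HS}.

Assume (a), and choose $f$ and $B'$ as in Proposition \ref{Chart} for a classical point of $Y$. The image of $B'$ in the coordinate ring of the cone over $Y\cap X_f$ is a finitely generated graded domain of dimension $n+1$, with $\Cinf$ in degree $0$. It contains the image of $R$. Thus $d_k(Y)=O(k^n)$, and (b) follows from Proposition \ref{LowerBound}.

Assume (c), and embed $X$ into a projective space by modular forms. The Zariski closure of $Y$ there is irreducible and has Hilbert function $O(k^n)$. So the Zariski closure $Y'$ of $Y$ in $X$ has dimension $n$. Its analytification is irreducible and contains $Y$ as a closed subspace of the same dimension, hence equals $Y$. This proves (a).

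Now let the conditions hold and take $f\in\CM_k(Y)$. The finiteness of the dimension is in Proposition \ref{UpperBound}. By Proposition \ref{Enough} (b) there are forms $g,g'\in R$, non-zero on $Y$, such that $fg$ and $g'$ have the same positive weight. By (c) the domain $\CM_*(Y)$ has transcendence degree at most $n+1$. So the meromorphic function $u:=fg/g'$ is algebraic over the function field $\Cinf(Y)$. It is separable, because it lies in the field of fractions of the completed local ring at a smooth point, and that field is separable over $\Cinf(Y)$.

Over a small dense open subvariety $U\subset Y$, the function $u$ is holomorphic and its minimal polynomial defines a connected finite \'etale covering $U'\to U$. Then $u$ is an analytic section of this covering. As $U^{\prime\,\an}$ is connected, the covering has degree one. Thus $f$ is a rational section of $\CL^k$. Being holomorphic on $Y^\nu$, it is regular there.
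\end{Proof}

\begin{Cor}\label{Pure}
A subvariety of $X$ of pure dimension $n\ge1$ is algebraic if and only if its volume is finite.
\end{Cor}

\begin{Proof}
If the forms of weight $m$ embed $X$, then each irreducible component has volume at least $m^{-n}$ by Theorem \ref{HS}. So a subvariety of finite volume has only finitely many components, and Theorem \ref{Main} applies to each.
\end{Proof}

\begin{Rem}\label{NotFine}
\rm Let $\Gamma<\GL_r(K)$ be any group which contains a lattice of $\SL_r(K)$ with finite index. It contains such a lattice $\Gamma'$ which is normal and whose torsion elements are all unipotent. For $r\ge3$ one imposes a congruence condition, and for $r=2$ this follows from the structure theorem in \cite[\S7]{Lubotzky}. Such a $\Gamma'$ is fine. Taking the quotient by $\Gamma/\Gamma'$ shows that $\Gamma\backslash\Omega$ is a normal quasi-projective variety. A subvariety of pure positive dimension is algebraic if and only if its preimage in $\Gamma'\backslash\Omega$ has finite volume.
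\end{Rem}

\section{Subvarieties of the Satake compactification}
\label{Sec:Satake}

Finally let $K=F_\infty$ for a global function field $F$, and let $A\subset F$ be the ring of functions regular outside $\infty$. Let $\Gamma$ be one of the congruence subgroups $\Gamma_g$ attached in \cite[\S8]{BBP} to a fine level, and let $L=L_g\subset F^r$ be the associated $A$-lattice. Then $\Gamma$ is a fine lattice in our sense. We use the following facts from \cite{Pink} and \cite[\S\S7--10]{BBP}.

The space $X$ is the analytification of a component $M$ of the moduli space, which is dense and open in a normal projective variety $\overline M$. The sheaf $\CL$ comes from an ample invertible sheaf on $\overline M$, denoted by the same letter. Fix a non-constant $a\in A$, and let $e_{L\omega}$ be the exponential function of $L\omega$. The higher coefficients $g_i$ of the Drinfeld module
$$\psi_a^{L\omega}(T)\ =\ aT\prod_{0\ne l\in a^{-1}L/L}\Bigl(1-\frac{T}{e_{L\omega}(l\omega)}\Bigr)\ =\ aT\Bigl(1+\sum_ig_i(\omega)\,T^{k_i}\Bigr)$$
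extend to sections of $\CL^{k_i}$ without common zero on $\overline M$.

Put $H:=\max_i\|g_i\|^{1/k_i}$. Then $\|\cdot\|_0:=H^{-k}\|\cdot\|$ extends to a continuous metric on $\CL^k$ over $\overline M{}^\an$.

\begin{Lem}\label{Height}
We have $\ c\,h_\Gamma^{-1}\le H\le c'h_\Gamma^{r-1}$ on $X$.
\end{Lem}

\begin{Proof}
Let $\lambda(\omega)$ be the smallest absolute value of a non-zero element of $L\omega$. We have $|e_{L\omega}(z)|\ge{\rm dist}(z,L\omega)$, with equality if $|z|<\lambda(\omega)$. So the smallest non-zero root of $\psi_a^{L\omega}$ has absolute value $\lambda(\omega)/|a|$. The Newton polygon therefore gives $H=|a|\,v^{1/r}/\lambda$. By (\ref{lower}) and the discreteness of $L$ we have $c\,v\,|\omega|^{1-r}\le\lambda\le c'|\omega|$. This proves the bounds with $h$ in place of $h_\Gamma$, and $H$ is $\Gamma$-invariant.
\end{Proof}

Thus Definition \ref{DefMF} does not change if $\|\cdot\|$ is replaced by $\|\cdot\|_0$. In particular all sections of $\CL^k$ over $\overline M$ are modular forms. They define an algebraic morphism from the variety of Theorem \ref{QP} to $M$ whose analytification is an isomorphism. So the two algebraic structures on $(X,\CL)$ agree.

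\begin{Thm}\label{Satake}
Let $Y\subset X$ be an irreducible closed analytic subvariety of positive dimension and finite volume. Then $Y$ is an algebraic subvariety of $M$. If $\overline Y$ denotes the normalisation of its closure in $\overline M$, then:
\begin{itemize}
\item[(a)] Restriction induces an isomorphism $H^0(\overline Y,\CL^k)\stackrel{\sim}{\longrightarrow}\CM_k(Y)$ for every integer $k$.
\item[(b)] The ring $\CM_*(Y)$ is a normal finitely generated $\Cinf$-algebra, and $\overline Y=\Proj\CM_*(Y)$.
\item[(c)] $\vol(Y)=\deg_\CL\overline Y$. In particular the volume is an integer.
\end{itemize}
\end{Thm}

\begin{Proof}
The subvariety is algebraic by Theorem \ref{Main}. A section over $\overline Y$ is bounded for $\|\cdot\|_0$, hence is a modular form by Lemma \ref{Height}.

Conversely let $f\in\CM_k(Y)$, and choose a cusp form $s\in\CP$ which is non-zero on $Y$. By Theorem \ref{Main} both are rational sections over $\overline Y$. For every $j\ge0$ the product $f^js$ is a cusp form on $Y$, so it is bounded for $\|\cdot\|_0$ and has no pole on $\overline Y$. Thus $j\cdot{\rm ord}_D(f)+{\rm ord}_D(s)\ge0$ for all $j$ and every prime divisor $D\subset\overline Y$. It follows that ${\rm ord}_D(f)\ge0$. As $\overline Y$ is normal, this proves (a).

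Since $\CL$ is ample on $\overline Y$, assertion (b) follows from (a). Assertion (c) follows from (a) and Theorem \ref{HS}.
\end{Proof}

\begin{Rem}
\rm For $Y=X$, comparing (a) with \cite[Thm.\,10.9]{BBP} shows that $\CM_k(X)$ is the space of modular forms defined there by $u$-expansions. So Definition \ref{DefMF} extends that definition, and Theorem \ref{Satake} extends the comparison over $\Cinf$ and the finite generation in \cite[Thm.\,11.1]{BBP} from $X$ to all its subvarieties of finite volume. By Theorem \ref{Main} no other irreducible subvariety of positive dimension admits such a comparison.
\end{Rem}

\begin{thebibliography}{99}
\small

\bibitem{BB} W.~L. Baily, A. Borel, Compactification of arithmetic quotients of bounded symmetric domains, \emph{Ann. of Math.} 84 (1966).

\bibitem{BBP} D. Basson, F. Breuer, R. Pink, Drinfeld modular forms of arbitrary rank, Part II: Comparison with algebraic theory, arXiv:1805.12337.

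\bibitem{BP} M. Berger-Guesneau, M. Papikian, Non-Archimedean Poincar\'e series and geodesics on the Bruhat--Tits tree, arXiv:2609.23964.

\bibitem{Ber90} V.~G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem{Ber93} V.~G. Berkovich, \'Etale cohomology for non-Archimedean analytic spaces, \emph{Publ. Math. IH\'ES} 78 (1993).

\bibitem{Bishop} E. Bishop, Conditions for the analyticity of certain sets, \emph{Michigan Math. J.} 11 (1964).

\bibitem{CLD} A. Chambert-Loir, A. Ducros, Formes diff\'erentielles r\'eelles et courants sur les espaces de Berkovich, arXiv:1204.6277v1.

\bibitem{Conrad} B. Conrad, Irreducible components of rigid spaces, \emph{Ann. Inst. Fourier} 49 (1999).

\bibitem{Dat} J.-F. Dat, Espaces sym\'etriques de Drinfeld et correspondance de Langlands locale, \emph{Ann. Sci. \'Ecole Norm. Sup.} 39 (2006).

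\bibitem{Drinfeld} V.~G. Drinfeld, Elliptic modules, \emph{Mat. Sbornik} 94 (1974).

\bibitem{Gekeler} E.-U. Gekeler, On Drinfeld modular forms of higher rank VII: Expansions at the boundary, \emph{J. Number Theory} 269 (2025).

\bibitem{Haeberli} S. H\"aberli, Satake compactification of analytic Drinfeld modular varieties, \emph{J. Number Theory} 219 (2021).

\bibitem{Harder} G. Harder, Minkowskische Reduktionstheorie \"uber Funktionenk\"orpern, \emph{Invent. Math.} 7 (1969).

\bibitem{Kapranov} M.~M. Kapranov, On cuspidal divisors on the modular varieties of elliptic modules, \emph{Izv. Akad. Nauk SSSR} 51 (1987).

\bibitem{KK} K. Kaveh, A.~G. Khovanskii, Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory, \emph{Ann. of Math.} 176 (2012).

\bibitem{Ku80} A. Kurihara, Construction of $p$-adic unit balls and the Hirzebruch proportionality, \emph{Amer. J. Math.} 102 (1980).

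\bibitem{Ku94} A. Kurihara, On $p$-adic Poincar\'e series and Shimura curves, \emph{Internat. J. Math.} 5 (1994).

\bibitem{Lang} S. Lang, \emph{Fundamentals of Diophantine geometry}, Springer, 1983.

\bibitem{LRS} G. Laumon, M. Rapoport, U. Stuhler, $\cal D$-elliptic sheaves and the Langlands correspondence, \emph{Invent. Math.} 113 (1993).

\bibitem{LM} R. Lazarsfeld, M. Musta\c t\u a, Convex bodies associated to linear series, \emph{Ann. Sci. \'Ecole Norm. Sup.} 42 (2009).

\bibitem{Lubotzky} A. Lubotzky, Lattices in rank one Lie groups over local fields, \emph{Geom. Funct. Anal.} 1 (1991).

\bibitem{Margulis} G.~A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{MZ} N. Mok, J.-Q. Zhong, Compactifying complete K\"ahler--Einstein manifolds of finite topological type and bounded curvature, \emph{Ann. of Math.} 129 (1989).

\bibitem{Mumford} D. Mumford, An analytic construction of degenerating curves over complete local rings, \emph{Compositio Math.} 24 (1972).

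\bibitem{Mustafin} G.~A. Mustafin, Nonarchimedean uniformization, \emph{Math. USSR Sbornik} 34 (1978).

\bibitem{Pink} R. Pink, Compactification of Drinfeld modular varieties and Drinfeld modular forms of arbitrary rank, \emph{Manuscripta Math.} 140 (2013).

\bibitem{Raghunathan} M.~S. Raghunathan, Discrete subgroups of algebraic groups over local fields of positive characteristics, \emph{Proc. Indian Acad. Sci. Math. Sci.} 99 (1989).

\bibitem{SS} P. Schneider, U. Stuhler, The cohomology of $p$-adic symmetric spaces, \emph{Invent. Math.} 105 (1991).

\bibitem{SY} Y.-T. Siu, S.-T. Yau, Compactification of negatively curved complete K\"ahler manifolds of finite volume, in \emph{Seminar on Differential Geometry}, Princeton, 1982.

\bibitem{Springer} T.~A. Springer, Reduction theory over global fields, \emph{Proc. Indian Acad. Sci. Math. Sci.} 104 (1994).

\bibitem{Venky} T.~N. Venkataramana, On superrigidity and arithmeticity of lattices in semisimple groups over local fields of arbitrary characteristic, \emph{Invent. Math.} 92 (1988).

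\bibitem{Vig98} M.-F. Vign\'eras, Induced $R$-representations of $p$-adic reductive groups, \emph{Selecta Math.} 4 (1998).

\bibitem{Vig02} M.-F. Vign\'eras, Modular representations of $p$-adic groups and of affine Hecke algebras, \emph{Proc. ICM Beijing} (2002), arXiv:math/0304330.

\end{thebibliography}

\end{document}
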